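# Robust computation of linear models from any constant fraction of subgaussian inliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a constant fraction of a dataset, possibly a small one, is sampled from a distribution on or near a subspace, and that an adversary supplies all the other points. We give a polynomial-time method, called GLEANER, that returns a list of linear models, one of which fits the inliers. Apart from a polynomial sample size, it requires only that the inlier distribution be subgaussian relative to its own second moments. Without noise, recovery is exact in every dimension and codimension. With noise, the residual is within a dimension-free factor of the best possible. Earlier guarantees of this accuracy require the inliers to be certifiably anti-concentrated. We assume no anti-concentration, so the result covers the hypercube and other discrete or dependent data. The list has polynomial length, which is unavoidable. The analysis rests on a central limit theorem for solutions of a semidefinite relaxation of fixed degree.

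## 1 Introduction

The points that obey a linear model are often a minority of the data, and their distribution is often far from Gaussian. Three settings illustrate the situation.

- **Several models at once.** When data lie on a union of subspaces, as in motion segmentation, the points on each subspace are outliers for the others.
- **Discrete measurements.** Genotypes and binary features take few values. Many different hyperplanes then contain a constant fraction of the clean data.
- **Untrusted sources.** In pooled data, nothing can be assumed about the outliers. They may even be chosen after the inliers are seen.

A method for these settings must tolerate a majority of adversarial outliers, and it cannot count on the inliers being in general position. This paper shows that both demands can be met in polynomial time when the inliers have subgaussian tails.

### 1.1 Notation and Preliminaries

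The symbols $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_{S_1}$ denote the Euclidean or spectral norm, the Frobenius norm, and the Schatten 1-norm. The semidefinite order is $\preceq$, and $\Pi_L$ is the orthoprojector onto $L$. A *density matrix* is positive semidefinite with trace one. A dataset is a finite multiset, and $\operatorname{Avg}$ is an average over a dataset. The letters $g$ and $G$ stand for a standard normal variable and vector, independent of everything else.

A random vector $X$ is *$K$-subgaussian* if
$$\mathbb E\cosh\langle u,X\rangle\le e^{K^2\|u\|^2/2}\quad\text{for all }u.$$
It is *isotropic* if $\mathbb E XX^t=I$. Since $\cosh y\ge y^4/24$, a $K$-subgaussian vector satisfies $\mathbb E\langle u,X\rangle^4\le 11.1\,K^4\|u\|^4$.

### 1.2 Linear Modeling by Convex Relaxation

Let $\mathcal X$ consist of $N$ points in $\mathbb R^D$, among them an unknown set $\mathcal X_{\rm in}$ of $N_{\rm in}$ inliers. An oracle who knew the inliers could minimize the *total inlier residual*
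$$\mathcal R(M):=\sum_{x\in\mathcal X_{\rm in}}\|\Pi_{M^\perp}x\|\tag{1.1}$$
over $d$-dimensional subspaces $M$. Lerman, McCoy, Tropp, and Zhang [1] showed that a convex program, REAPER, can imitate this oracle.

Their guarantee is strongest when the outliers are unstructured. For data of unit norm, it tolerates fewer than $N_{\rm in}/(4d)$ outliers placed at a common point. Some assumption is needed to do much better. Hardt and Moitra [2] gave evidence that worst-case recovery is intractable once the inlier fraction falls below $d/D$.

### 1.3 Methods for a Majority of Outliers

When the inlier fraction $\alpha$ is below one half, the adversary can plant competing models, so one asks for a list of candidates. The known efficient methods that reach small error [10, 11, 12, 13] need the inliers to be *anti-concentrated*: no thin slab may hold more than about an $\alpha$ fraction of them. They also need a sum-of-squares proof of this property.

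The uniform distribution on the hypercube violates the assumption, and it rules out lists of bounded length [10]. For this reason, anti-concentration has been regarded as necessary for accurate recovery. We show that it can be dropped altogether once the list is allowed polynomial length.

### 1.4 A Tighter Relaxation

For hyperplanes, REAPER replaces the projector $vv^t$ onto the unit normal with a density matrix $Q$. We also keep track of higher moments of $v$.

A *pseudo-expectation* of even degree $k$ is a linear functional $\tilde{\mathbb E}$ on polynomials in $v\in\mathbb R^D$ of degree at most $k$ such that
$$\tilde{\mathbb E}1=1,\qquad \tilde{\mathbb E}f^2\ge0,\qquad \tilde{\mathbb E}\big[(\|v\|^2-1)f\big]=0$$
whenever the degrees permit. These are semidefinite constraints of size $D^{O(k)}$. Evaluation at a unit vector is an example. We call $\tilde{\mathbb E}$ *$\eta$-pinned* at a density matrix $Q$ if
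$$\tilde{\mathbb E}\langle M,\ vv^t-Q\rangle^2\le\eta\quad\text{for every symmetric $M$ with }\|M\|\le1.\tag{1.2}$$

### 1.5 Main Contributions

Our main result, Theorem 2.1, recovers the second moment matrix of the inliers up to a constant factor in every direction. Exact subspace recovery, a constant-factor approximation of the oracle problem (1.1), and robust regression all follow. The theorem holds for every constant $\alpha>0$ and every subgaussian inlier distribution.

Two observations drive the proof. First, a pinned pseudo-expectation looks Gaussian along *every* subgaussian random direction (Theorem A.1). It therefore cannot place many such points in a thin slab unless $Q$ already predicts this. Second, when pinning fails, a random update of $Q$ makes constant progress toward any fixed unknown normal with constant probability. Only $O(\log D)$ lucky updates are needed, so polynomially many trials suffice.

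The result concerns tractability. The exponents depend on $\alpha$ and $K$ and are very large, and we do not propose the method for numerical use.

### 1.6 Roadmap

Section 2 states the main theorem and derives it from two lemmata. Section 3 treats random inliers, noise, and the length of the list. Section 4 describes the random updates and counts the cost. Section 5 discusses related work. The appendices prove the central limit theorem and its consequence for slabs.

## 2 Theoretical Analysis of the GLEANER Method

### 2.1 A Deterministic Data Model

We ask only that finitely many moments of the inliers resemble those of a subgaussian vector after a linear change of variables.

**Table 2.1.** *The Light Tail Model*, with parameters $\alpha\in(0,1]$, $K\ge1$, and $k\ge4$.

| Symbol | Meaning |
|---|---|
| $Z$ | An isotropic $K$-subgaussian vector in $\mathbb R^r$, for any $r$ |
| $\mathcal Z$ | A dataset with $\lVert\operatorname{Avg}_{z\in\mathcal Z}z^{\otimes j}-\mathbb EZ^{\otimes j}\rVert_F\le1/k$ for each even $j\le k$ |
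| $W$ | An arbitrary $D\times r$ matrix |
| $\mathcal X_{\rm in}$ | The $N_{\rm in}$ inliers $Wz$, for $z\in\mathcal Z$ |
| $\mathcal X$ | Any dataset of $N\le N_{\rm in}/\alpha$ points that contains $\mathcal X_{\rm in}$ |
| $\Sigma_{\rm in}$ | The matrix $\operatorname{Avg}_{\rm in}xx^t$, where $\operatorname{Avg}_{\rm in}$ averages over $\mathcal X_{\rm in}$ |

The algorithm receives $\mathcal X$, $\alpha$, and $K$, and nothing else.

For unit $u$, the model gives $\operatorname{Avg}\langle u,z\rangle^2\ge3/4$ and $\operatorname{Avg}\langle u,z\rangle^4\le12K^4$. By Minkowski's inequality,
$$\big(\operatorname{Avg}_{\rm in}(x^tMx)^2\big)^{1/2}\le5K^2\operatorname{Avg}_{\rm in}x^tMx\quad\text{for all }M\succeq0.\tag{2.1}$$
Set $\gamma:=1/(100K^4)$. If $\mathcal E$ consists of at most $\gamma N_{\rm in}$ inliers, then (2.1) and Cauchy–Schwarz yield
$$\sum_{x\in\mathcal X_{\rm in}\setminus\mathcal E}xx^t\succeq\tfrac12N_{\rm in}\Sigma_{\rm in}.\tag{2.2}$$

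### 2.2 Performance of GLEANER with Deterministic Data

**Theorem 2.1 (Performance Analysis for GLEANER).** *Fix $\alpha\in(0,1]$ and $K\ge1$. There are integers $k$ and $p$ and a randomized algorithm with the following properties. Given $N$ points in $\mathbb R^D$, it performs $O((ND)^p)$ operations and lists $O((D\log 2N)^p)$ matrices. If the data conform to the Light Tail Model with parameters $(\alpha,K,k)$, then with probability at least $4/5$ the list contains a matrix $\widehat\Sigma$ such that*
$$\Sigma_{\rm in}\preceq\widehat\Sigma\preceq\kappa\,\Sigma_{\rm in},\qquad\kappa:=CK^{38}\alpha^{-8}.\tag{2.3}$$
*Here $C$ is an absolute constant.*

The theorem has several consequences.

1. **Exact recovery.** The range of $\widehat\Sigma$ equals $L:=\operatorname{span}\mathcal X_{\rm in}$. Neither $\dim L$ nor the conditioning of $W$ plays any role.

2. **A single answer when there is one.** Suppose $L$ is the only subspace of dimension at most $\dim L$ that contains $\alpha N$ data points. Among the listed ranges that contain $\alpha N$ points, the one of least dimension is then $L$.

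3. **Comparison with the oracle.** Let $\widehat L$ be a dominant $d$-dimensional invariant subspace of $\widehat\Sigma$. For every $d$,
$$\mathcal R(\widehat L)\le5K^2\sqrt\kappa\ \min_{\dim M=d}\mathcal R(M).$$
Indeed,
$$(\mathcal R(\widehat L)/N_{\rm in})^2\le\langle\Pi_{\widehat L^\perp},\widehat\Sigma\rangle\le\langle\Pi_{M^\perp},\widehat\Sigma\rangle\le\kappa\langle\Pi_{M^\perp},\Sigma_{\rm in}\rangle\le25K^4\kappa\,(\mathcal R(M)/N_{\rm in})^2,$$
where the last step uses (2.1) and Hölder's inequality.

4. **Regression.** Regard the last coordinate as a response. A minimizer $\theta$ of $(\theta,-1)^t\widehat\Sigma(\theta,-1)$ has mean squared error on the inliers within a factor $\kappa$ of the least possible. Noiseless responses are fitted exactly.

5. **All models at once.** There are at most $2^N$ admissible inlier sets. After $N+1$ independent runs, with probability at least $4/5$, the combined list serves all of them. This covers unions of subspaces, however they intersect.

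### 2.3 Two Lemmata

The first lemma says that a pinned pseudo-expectation finds little subgaussian mass in a thin slab, provided that we weight each point $x$ by $x^tQx$.

**Lemma 2.2 (Thin Slabs).** *Fix $K\ge1$ and $h\in(0,1]$. There are an even polynomial $R$ with $R\ge1$ on $[-h,h]$, a number $\eta\in(0,1)$, and an integer $k_0$ with the following property. In any dimension, if $X$ is $K$-subgaussian and $\tilde{\mathbb E}$ has degree at least $k_0$ and is $2\eta$-pinned at $Q$, then*
$$\mathbb E\big[X^tQX\cdot\tilde{\mathbb E}R(\langle X,v\rangle)^2\big]\le190\,hK.$$

Appendix B contains the proof.

The second lemma concerns a random walk on density matrices, Algorithm 4.1. Its input is a pair $\varepsilon,\eta\in(0,1)$ and a polynomial $F_Q(v)$ of degree at most $k$ whose coefficients are linear in $Q$. A *witness* is a pair $(Q,\tilde{\mathbb E})$ in which $\tilde{\mathbb E}$ has degree $k$, is $2\eta$-pinned at $Q$, and satisfies $\tilde{\mathbb E}F_Q\ge\varepsilon/2$.

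**Lemma 2.3 (Random Search).** *The walk visits at most $T:=\lfloor160\eta^{-1}\log D\rfloor+1$ density matrices. Fix any unit vector $v_\star$. With probability at least $10^{-T}$, the walk returns a witness or visits a matrix $Q$ with $F_Q(v_\star)<\varepsilon$.*

Section 4.1 contains the proof.

### 2.4 The Method

For a sufficiently large absolute constant $C_0$, define
$$K_1:=K\sqrt{3/\alpha},\quad A:=\frac{40}\gamma,\quad B:=C_0AK_1^4,\quad\delta:=\frac\gamma{32B},\quad\varepsilon:=\frac{\alpha\delta}2,\quad h:=\frac\varepsilon{400AK_1}.$$
Take $R$, $\eta$, and $k_0$ from Lemma 2.2, applied with $K_1$ and $h$. Choose an even $k\ge k_0$ that is large in terms of these quantities, and put $J:=\lceil10^T\log(10N)\rceil$.

For $S\subset\mathcal X$, write $\langle q\rangle_S:=N^{-1}\sum_{x\in S}q(x)$ and $\Sigma_S:=\langle xx^t\rangle_S$. We work in the range of $\Sigma_S$ with the whitened points $\hat x:=\Sigma_S^{-1/2}x$. Define
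$$F_Q(v):=\big\langle\,\hat x^tQ\hat x\cdot R(\langle\hat x,v\rangle)^2\,\big\rangle_S.\tag{2.4}$$

> **Algorithm 2.1.** *GLEANER*
>
> **Input:** A dataset $S$, initially $S=\mathcal X$.
>
> **Output:** A list of matrices.
>
> **Procedure:**
> 1. If $\Sigma_S=0$, list the zero matrix and stop. Otherwise, whiten the points.
> 2. Maximize $\langle\tilde{\mathbb E}\langle\hat x,v\rangle^4\rangle_S$ over pseudo-expectations, to within $B/2$. If the value found is at least $B/2$, set $q(x):=\tilde{\mathbb E}\langle\hat x,v\rangle^4$ and go to Step 4.
> 3. Run $J$ independent walks on (2.4). If one returns a witness $(Q,\tilde{\mathbb E})$, set $q(x):=\hat x^tQ\hat x\cdot\tilde{\mathbb E}R(\langle\hat x,v\rangle)^2$ and go to Step 4. Otherwise, go to Step 5.
> 4. *Filter.* Delete one point of $S$, chosen with probability proportional to $q$. Return to Step 1.
> 5. *Cut.* List $(2/\alpha)\Sigma_S$. For each $Q$ visited in the last execution of Step 3, call the algorithm on $\{x\in S:\hat x^tQ\hat x\le1/2\}$.

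### 2.5 Proof of Theorem 2.1

**There are few cuts.** In Step 5, let $s(x):=\hat x^tQ\hat x$. Whitening gives $\langle s\rangle_S=1$. Since Step 2 did not lead to a filter, $\langle\langle\hat x,v\rangle^4\rangle_S\le B$ for every unit $v$, and so $\langle s^2\rangle_S\le B$ by convexity. The points with $s>1/2$ contribute at least $1/2$ to $\langle s\rangle_S$. By Cauchy–Schwarz, there are at least $N/(4B)$ of them. Hence every branch of the recursion has at most $4B$ cuts. Section 4.2 derives the cost bounds from this fact.

**Filters rarely delete inliers.** Call $S$ *sound* if it omits at most $\gamma N_{\rm in}/2$ inliers. For sound $S$, relation (2.2) gives
$$\Sigma_S\succeq\frac\alpha2\Sigma_{\rm in}\succeq\frac\alpha3WW^t.\tag{2.5}$$
Therefore $X:=\Sigma_S^{-1/2}WZ$ is $K_1$-subgaussian. For even $j\le k$, its moment tensor of order $j$ is within $(3/\alpha)^{j/2}/k$ of $\operatorname{Avg}_{\rm in}\hat x^{\otimes j}$ in Frobenius norm.

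Each score $q$ is a fixed linear combination of terms $\langle\Lambda,\hat x^{\otimes j}\rangle$ with $j$ even, where $\Lambda$ is $\tilde{\mathbb E}v^{\otimes j}$ or $Q\otimes\tilde{\mathbb E}v^{\otimes(j-2)}$. These tensors have Frobenius norm at most one. For $k$ large enough, it follows that
$$\operatorname{Avg}_{\rm in}q\le\mathbb E\,q(WZ)+10hK_1.$$
In Step 2, Lemma A.3 now gives $\operatorname{Avg}_{\rm in}q\le C_0K_1^4/2=B/(2A)$. In Step 3, Lemma 2.2 gives $\operatorname{Avg}_{\rm in}q\le200hK_1=\varepsilon/(2A)$. In both cases $q\ge0$ and $\langle q\rangle_S\ge A\operatorname{Avg}_{\rm in}q$. Thus a filter applied to a sound set deletes an inlier with probability at most $N_{\rm in}/(AN)$.

**Some cut spares the inliers.** Call $S$ *finished* if $\Sigma_{\rm in}\succeq(\gamma h^2/2)\Sigma_S$. Call $Q$ *good* if $\operatorname{Avg}_{\rm in}\hat x^tQ\hat x\le\delta$. The cut defined by a good matrix deletes at most $2\delta N_{\rm in}$ inliers.

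Suppose $S$ is sound and unfinished. Then some unit vector $v_\star$ satisfies $\operatorname{Avg}_{\rm in}\langle\hat x,v_\star\rangle^2<\gamma h^2/2$. At most $\gamma N_{\rm in}$ inliers are missing from $S$ or have $|\langle\hat x,v_\star\rangle|>h$. Since $R\ge1$ on $[-h,h]$, relation (2.2) implies
$$F_Q(v_\star)\ge\frac\alpha2\operatorname{Avg}_{\rm in}\hat x^tQ\hat x\quad\text{for every }Q.$$
Consequently, $F_Q(v_\star)<\varepsilon$ forces $Q$ to be good. By Lemma 2.3, the probability that Step 3 produces neither a witness nor a good matrix is at most $(1-10^{-T})^J\le1/(10N)$.

**Conclusion.** Follow one branch of the recursion, choosing a good matrix at each cut. Stop with success when the algorithm lists the matrix of a sound, finished set. Stop with failure if $S$ becomes unsound, or if no good matrix is available when one is needed.

The cuts on this branch delete at most $4B\cdot2\delta N_{\rm in}=\gamma N_{\rm in}/4$ inliers. There are at most $N$ filters, so they delete at most $N_{\rm in}/A$ inliers in expectation. By Markov's inequality, $S$ becomes unsound with probability at most $4/(\gamma A)=1/10$. Step 3 is executed at most $N$ times, so the second kind of failure also has probability at most $1/10$.

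The branch terminates because $S$ shrinks, and a set with $\Sigma_S=0$ is finished. On success, (2.5) gives
$$\Sigma_{\rm in}\preceq\frac2\alpha\Sigma_S\preceq\frac4{\alpha\gamma h^2}\Sigma_{\rm in}.$$
Finally, $h$ is an absolute constant times $\alpha^{7/2}K^{-17}$, which yields (2.3). ∎

## 3 Theoretical Example: Independent Inliers

### 3.1 Analysis of the Random Model

Suppose the inlier distribution satisfies
$$\mathbb E\cosh\langle u,X\rangle\le\exp\big(K^2\,\mathbb E\langle u,X\rangle^2/2\big)\quad\text{for all }u.\tag{3.1}$$
Equivalently, $X=WZ$ with $Z$ isotropic and $K$-subgaussian in dimension $r=\operatorname{rank}\mathbb EXX^t$. Every centered Gaussian and every linear image of the uniform distribution on $\{\pm1\}^n$ satisfies (3.1) with $K=1$. In particular, so do the inliers in the Haystack Model of [1].

**Theorem 3.1 (Independent Inliers).** *Draw $N_{\rm in}\ge C(K,k)\,r^k$ independent inliers from a distribution that satisfies (3.1). With probability at least $0.99$, every dataset of at most $N_{\rm in}/\alpha$ points that contains them conforms to the Light Tail Model.*

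*Proof.* By independence, $\mathbb E\|\operatorname{Avg}z^{\otimes j}-\mathbb EZ^{\otimes j}\|_F^2\le\mathbb E\|Z\|^{2j}/N_{\rm in}\le(CK^2jr)^j/N_{\rm in}$. Apply Markov's inequality for each even $j\le k$. ∎

### 3.2 Noisy Inliers

The noise itself need not have light tails, and it may depend on the signal.

**Corollary 3.2.** *Let the inliers be independent copies of $WZ+\nu$, where $Z$ is isotropic and $K$-subgaussian and $\mathbb E\|\nu\|\le\omega$ for a known $\omega>0$. Suppose $W$ has rank $d$, range $L$, and least nonzero singular value $\sigma_d$. Assume that $N_{\rm in}\ge\alpha N$ and that $N_{\rm in}$ exceeds a polynomial in $D$ determined by $\alpha$ and $K$. In polynomial time, one can compute a list that, with probability at least $3/4$, contains a subspace $\widehat L$ with*
$$\|\Pi_{\widehat L}-\Pi_L\|\le CK^{23}\alpha^{-4}\,\omega/\sigma_d.$$

*Proof.* Put $\omega':=100K^4\omega$, and add an independent copy of $\omega'G$ to each data point. The event $\Omega:=\{\|\nu\|\le\omega'\}$ has probability at least $1-\gamma$. The fourth moment bound gives $\mathbb E[ZZ^t\mid\Omega]\succeq I/2$.

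Let $X'$ be $WZ+\nu+\omega'G$ conditioned on $\Omega$. Then
$$\mathbb E\langle u,X'\rangle^2\ge\omega'^2\|u\|^2+\big[\|W^tu\|/\sqrt2-\omega'\|u\|\big]_+^2\ge c\,\big(\|W^tu\|+\omega'\|u\|\big)^2.$$
The subgaussian constant of $\langle u,X'\rangle$ is at most $CK(\|W^tu\|+\omega'\|u\|)$. So $X'$ satisfies (3.1) with constant $CK$.

With probability at least $0.98$, half of the inliers or more fall in $\Omega$. Regard only these as inliers, and apply Theorems 3.1 and 2.1 with $\alpha/2$ and $CK$. Some listed matrix satisfies $\widehat\Sigma\succeq cWW^t$ and $\lambda_{d+1}(\widehat\Sigma)\le C\kappa\omega'^2$. Let $\widehat L$ be its dominant $d$-dimensional invariant subspace. Every unit $u\perp\widehat L$ obeys $c\sigma_d^2\|\Pi_Lu\|^2\le C\kappa\omega'^2$. The two subspaces have equal dimension, so this is the stated bound. ∎

### 3.3 The Length of the List

**Proposition 3.3.** *Let $\alpha\le1/2$ and $K=\sqrt2$. Let $m$ be the largest even integer at most $1/(2\alpha^2)$, and let $D\ge m$. Any method that lists the inlier subspace with probability $4/5$ throughout the Light Tail Model needs lists of length at least $\frac45\binom Dm$.*

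*Proof.* Take $\mathcal X=\{\pm1\}^D$. Choose $m$ coordinates, and let the inliers be the points where these sum to zero. Their fraction is at least $(2m)^{-1/2}\ge\alpha$.

To sample a uniform inlier, pair the chosen coordinates at random, give each pair opposite random signs, and sign the other coordinates independently. This shows that $\mathbb E\cosh\langle u,X\rangle\le e^{\|u\|^2}$. The matrix $\mathbb EXX^t$ dominates the projector onto the hyperplane, so (3.1) holds with $K=\sqrt2$. Thus one dataset has $\binom Dm$ correct answers, and each must be listed with probability $4/5$. ∎

## 4 A Randomized Reweighting Algorithm

### 4.1 The Walk and the Proof of Lemma 2.3

At a density matrix $Q$, consider the zero-sum game with payoff
$$\pi\,(\tilde{\mathbb E}F_Q-\varepsilon)+(1-\pi)\,\eta-\tilde{\mathbb E}\,\Psi(vv^t-Q).\tag{4.1}$$
The maximizer chooses a pseudo-expectation of degree $k$. The minimizer chooses $\pi\in[0,1]$ and a quadratic form $\Psi=\sum_i\langle M_i,\cdot\rangle^2$, where the $M_i$ are symmetric and $\sum_iM_i^2\preceq(1-\pi)I$.

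The matrix $\sum_iM_i^2$ is a linear function of the positive-semidefinite form $\Psi$. So both strategy sets are compact and are described by semidefinite constraints, and the payoff is affine in each strategy.

Put $\zeta:=\min\{\varepsilon/2,\eta\}$, and compute a pair of strategies with duality gap at most $\zeta/2$. One of two cases occurs.

- **(a)** The computed $\tilde{\mathbb E}$ earns at least $-\zeta$ against every reply. The replies $(\pi,\Psi)=(1,0)$ and $(0,\langle M,\cdot\rangle^2)$ show that $(Q,\tilde{\mathbb E})$ is a witness.
- **(b)** The computed $(\pi,\Psi)$ makes the payoff negative against every $\tilde{\mathbb E}$. If $\pi<1$, divide each $M_i$ by $\sqrt{1-\pi}$. Testing against evaluation at a unit vector $v$, we obtain
$$\sum_iM_i^2\preceq I,\qquad F_Q(v)\ge\varepsilon\ \Longrightarrow\ \sum_i\langle M_i,vv^t-Q\rangle^2\ge\eta.\tag{4.2}$$
If $\pi=1$, no unit vector has $F_Q(v)\ge\varepsilon$, and (4.2) holds with all $M_i=0$.

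> **Algorithm 4.1.** *Random walk on density matrices*
>
> **Input:** The polynomials $F_Q$ and the parameters $\varepsilon,\eta$.
>
> **Output:** A witness, or the matrices visited.
>
> **Procedure:** Set $H\leftarrow0$ and $\beta:=\sqrt\eta/80$. Repeat $T$ times:
> 1. Visit $Q:=e^H/\operatorname{tr}e^H$, and solve the game (4.1).
> 2. In case (a), return the witness.
> 3. In case (b), draw independent standard normal $g_i$. Set $M:=\sum_ig_i(M_i-\langle M_i,Q\rangle I)$ and $H\leftarrow H+\beta M$.

*Proof of Lemma 2.3.* The potential $\Phi:=\log\operatorname{tr}e^H-v_\star^tHv_\star$ is nonnegative, and initially it is at most $\log D$. Consider a step in case (b) with $F_Q(v_\star)\ge\varepsilon$.

Let $\Delta:=\log\operatorname{tr}e^{H+\beta M}-\log\operatorname{tr}e^H$. Convexity gives $\Delta\ge\beta\langle M,Q\rangle=0$. For fixed symmetric matrices $A_i$, Lieb's theorem implies [24, Cor. 3.3 and Lem. 4.3] that
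$$\mathbb E\operatorname{tr}\exp\Big(H+\sum_ig_iA_i\Big)\le\operatorname{tr}\exp\Big(H+\frac12\sum_iA_i^2\Big).$$
Since $\langle M_i,Q\rangle^2\le\langle M_i^2,Q\rangle$, we have $\sum_i(M_i-\langle M_i,Q\rangle I)^2\preceq4I$. Therefore $\mathbb E\Delta\le2\beta^2$, and $\Delta\le40\beta^2$ with probability at least $0.95$.

By (4.2), the variable $v_\star^tMv_\star$ is centered normal with variance at least $\eta$. It exceeds $\sqrt\eta$ with probability at least $0.15$. So, with probability at least $1/10$, the potential falls by at least $\beta\sqrt\eta-40\beta^2=\eta/160$.

Consequently, with probability at least $10^{-T}$, the potential falls by this amount at every step until the event in the lemma occurs. It cannot fall $T$ times, because $T\eta/160>\log D$. ∎

### 4.2 Computational Costs

We count operations on real numbers and allow spectral decompositions, scalar exponentials, and random sampling. Whitened points of $S$ satisfy $\|\hat x\|^2\le N$. Each convex program therefore has dimension $D^{O(k)}$ and polynomially bounded coefficients, and it is needed only to a fixed accuracy. The ellipsoid method solves it in polynomial time.

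One call of Algorithm 2.1 solves at most $N(JT+1)$ programs and lists one matrix. The recursion has depth at most $4B$ and branching at most $JT=O(D^{400/\eta}\log2N)$. These estimates give the cost and the list length in Theorem 2.1.

## 5 Related Work

### 5.1 Robust Subspace Recovery

The survey [3] covers the classical estimators and the convex formulations. Under general position assumptions, inlier fractions above $d/D$ are handled by the algorithms of Hardt and Moitra [2] and by Tyler's M-estimator [4], whose behavior at the threshold is analyzed in [5]. Smaller fractions are possible when the outliers are random [6] or randomly perturbed [7]. Gao et al. [8] obtain approximate guarantees for worst-case data through confidence ellipsoids. Our theorem restricts only the inliers, but it needs many more samples than REAPER or Tyler's estimator.

### 5.2 List-Decodable Estimation

Charikar, Steinhardt, and Valiant [9] developed list decoding as a model for untrusted data. The works closest to ours treat regression [10], subspaces [11, 12], and covariance matrices [13]. In particular, Ivkov and Kothari [13] obtain a guarantee of the form (2.3) for inliers that are certifiably anti-concentrated and have certifiably hypercontractive quadratic polynomials. Bakshi et al. [14] extend anti-concentration certificates to further distributions at quasi-polynomial cost. Where they apply, these methods give lists of bounded length.

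Without anti-concentration, Bakshi and Kothari [12] estimate the projector to Frobenius error $O(1/\alpha)$, and Diakonikolas et al. [15] give a related bound for covariance matrices. Such bounds do not locate a hyperplane, since any two hyperplane projectors are within $\sqrt2$ of each other. On the hypercube, the regression algorithm of [10] requires coefficients of equal magnitude. To our knowledge, exact recovery in polynomial time at every constant $\alpha$ was not known even for linear images of the hypercube.

Diakonikolas, Hopkins, Pensia, and Tiegel [16] proved that moment upper bounds are certifiable for every subgaussian distribution. This gives covariance estimation under (3.1) when the outlier fraction is a sufficiently small constant. Storozhenko [17] proved a log-concave analogue.

### 5.3 Precedents for the Method

Lemma A.3 is the theorem of [16], and our proof follows their use of Talagrand's comparison theorem. Filtering and branching come from algorithmic robust statistics [18]. The walk uses the potential of matrix multiplicative weights [19], with Gaussian steps in the spirit of stochastic localization [20]. Reweighting until a relaxation becomes nearly deterministic is a known rounding principle [21].

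Theorem A.1 is related to Sudakov's theorem on typical projections [22], and its proof uses Lindeberg's replacement scheme. Adding Gaussian noise to control the complexity of a polynomial map is inspired by Latała's work on Gaussian chaos [23].

## A A Central Limit Theorem for Pinned Pseudo-Expectations

**Theorem A.1.** *Fix $K\ge1$, an integer $j\ge1$, and $\zeta>0$. There are $\eta>0$ and $k_0$, independent of the dimension, with the following property. Let $\tilde{\mathbb E}$ have degree at least $k_0$ and be $\eta$-pinned at $Q:=\tilde{\mathbb E}vv^t$. Choose coordinates so that $Q=\operatorname{diag}(\lambda_1\ge\dots\ge\lambda_D)$. For any $K$-subgaussian $X$, put $a:=\sqrt{\lambda_1}X_1$ and $b:=(\sum_{i\ge2}\lambda_iX_i^2)^{1/2}$. Then*
$$\mathbb E_X\Big|\tilde{\mathbb E}\langle X,v\rangle^{2j}-\mathbb E_g(a+bg)^{2j}\Big|^2\le\zeta.$$

The statement is even in $X$. After multiplying $X$ by a random sign, we may assume that $\mathbb Ee^{\langle u,X\rangle}\le e^{K^2\|u\|^2/2}$. We take $\eta\le1$ and take the degree large enough, in terms of $j$, for every use of Cauchy–Schwarz below.

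### A.1 Tools

We use two properties of pseudo-expectations repeatedly. If $\|V\|\le1$, then $\tilde{\mathbb E}[\|Vv\|^2f^2]\le\tilde{\mathbb E}f^2$. Also, Cauchy–Schwarz shows that, for a vector $u$ of polynomials,
$$\tilde{\mathbb E}uu^t\preceq\lambda I\quad\Longrightarrow\quad\|\tilde{\mathbb E}fu\|^2\le\lambda\,\tilde{\mathbb E}f^2.\tag{A.1}$$

For a fixed orthoprojector $\Pi$ of rank $r$,
$$\mathbb E\,e^{\|\Pi X\|^2/(4K^2)}=\mathbb E\,e^{\langle\Pi G,X\rangle/(\sqrt2K)}\le\mathbb E\,e^{\|\Pi G\|^2/4}=2^{r/2}.\tag{A.2}$$

**Fact A.2** (Talagrand's comparison theorem; see [25, Sec. 8.6])**.** *For every seminorm $\mathcal N$ and every $r\ge1$, we have $\|\mathcal N(X)\|_{L^r}\le CK\sqrt r\ \mathbb E\mathcal N(G)$, where $C$ is absolute.*

**Lemma A.3 (Moments [16]).** *For any pseudo-expectation of degree at least $p$, with $p$ even, and for any matrix $V$ and $r\ge1$,*
$$\big\|(\tilde{\mathbb E}\langle X,Vv\rangle^p)^{1/p}\big\|_{L^r}\le CK\sqrt{pr}\,\big(\tilde{\mathbb E}\|Vv\|^p\big)^{1/p}.$$

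*Proof.* The form $x\mapsto\tilde{\mathbb E}\langle x,Vv\rangle^p$ is even, nonnegative, and homogeneous, and its Hessian is positive semidefinite. Its $p$th root is therefore a seminorm. The Gaussian mean of the form is $(p-1)!!\,\tilde{\mathbb E}\|Vv\|^p$. Apply Fact A.2. ∎

By repeated Cauchy–Schwarz, the pseudo-expectation of a fixed product of factors $\langle X,V_iv\rangle$ and $\|V_iv\|^2$, with $\|V_i\|\le1$, is bounded in each $L^r$ independently of the dimension. So is $X^tQX$, by Minkowski's inequality. We refer to these estimates as the *moment bounds*.

**Lemma A.4 (Small Correlations).** *Let $\tilde{\mathbb E}$ be as in Theorem A.1. For $i=1,2$, let $u_i=V_iv$, where $\|V_i\|\le1$ and $\tilde{\mathbb E}u_iu_i^t\preceq\lambda I$ with $\lambda>0$. For a polynomial $f$, put $\Delta:=\tilde{\mathbb E}[f\,(u_1u_2^t-\tilde{\mathbb E}u_1u_2^t)]$. Then*
$$\|\Delta\|_{S_1}^2\le\eta\,\tilde{\mathbb E}f^2\qquad\text{and}\qquad\|\Delta\|_F^2\le5\lambda\eta^{1/4}(\tilde{\mathbb E}f^4)^{1/2}.$$

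*Proof.* We have $\Delta=V_1\tilde{\mathbb E}[f(vv^t-Q)]V_2^t$. Norm duality, Cauchy–Schwarz, and (1.2) give the first bound.

Let $\Pi$ project onto the top $r:=\lfloor\sqrt\eta/\lambda\rfloor$ left singular vectors of $\Delta$, or onto all of them if there are fewer. Then
$$\|(I-\Pi)\Delta\|_F^2\le\|\Delta\|_{S_1}^2/(r+1)\le\lambda\sqrt\eta\ \tilde{\mathbb E}f^2.$$
Put $f_0:=f-\tilde{\mathbb E}f$, so that $\Delta=\tilde{\mathbb E}[f_0u_1u_2^t]$ and $\tilde{\mathbb E}f_0^4\le16\tilde{\mathbb E}f^4$. Observe that $\tilde{\mathbb E}\|\Pi u_1\|^4\le\tilde{\mathbb E}\|\Pi u_1\|^2\le r\lambda\le\sqrt\eta$. Applying (A.1) to each row gives
$$\|\Pi\Delta\|_F^2\le\lambda\,\tilde{\mathbb E}\big[f_0^2\|\Pi u_1\|^2\big]\le4\lambda\eta^{1/4}(\tilde{\mathbb E}f^4)^{1/2}.$$
Add the two estimates. ∎

**Lemma A.5 (Limited Information).** *Let $\xi$ be symmetric and $K$-subgaussian, and let the mutual information of $\xi$ and $Y$ be at most $\iota$. There is an orthoprojector $\Pi=\Pi(Y)$ for which $\xi':=\Pi\xi$ and $\xi'':=\xi-\xi'$ satisfy*
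$$\mathbb E\|\xi'\|^2\le8K^2\iota\qquad\text{and}\qquad\mathbb E[\xi''\xi''^{\,t}\mid Y]\preceq4K^2I.$$

*Proof.* Let $\Pi$ be the spectral projector of $\Xi:=\mathbb E[\xi\xi^t\mid Y]$ for the eigenvalues above $4K^2$. The second claim is immediate.

Put $w:=\langle\Pi,\Xi\rangle/(4K^2)$, and note that $\operatorname{rank}\Pi\le w$. For each value of $Y$, the variational formula for relative entropy and (A.2) give
$$w\le\operatorname{KL}(\mathbb P_{\xi\mid Y}\,\|\,\mathbb P_\xi)+\tfrac12\operatorname{rank}\Pi.$$
Hence $w\le2\operatorname{KL}(\mathbb P_{\xi\mid Y}\|\mathbb P_\xi)$. Average over $Y$. ∎

### A.2 Adding One Block of Coordinates

For the rest of this appendix, $C$ may depend on $K$ and $j$. The symbol $o(1)$ denotes a quantity that vanishes as $\eta\to0$, uniformly in $D$, $X$, $\tilde{\mathbb E}$, and the choice of coordinate blocks. Its rate may depend on $K$, $j$, and the fixed auxiliary parameters $\sigma$ and $\mu$ below.

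Pinning gives $\tilde{\mathbb E}(v_1^2-\lambda_1)^2\le\eta$ and $\tilde{\mathbb E}(2v_1v_2)^2\le\eta$. Therefore
$$\lambda_2^2\le\lambda_1\lambda_2=\tilde{\mathbb E}v_1^2v_2^2-\tilde{\mathbb E}\big[(v_1^2-\lambda_1)v_2^2\big]\le2\sqrt\eta.\tag{A.3}$$
For a set $\mathcal J$ of coordinates, let $Q_{\mathcal J}$ be the corresponding principal submatrix. Factoring a difference of powers and using (1.2), we also find that
$$\big|\tilde{\mathbb E}\|v_{\mathcal J}\|^{2r}-(\operatorname{tr}Q_{\mathcal J})^r\big|\le r\sqrt\eta.\tag{A.4}$$

The next lemma takes the place of independence in Lindeberg's argument.

**Lemma A.6.** *Let $\mathcal I=\{1,\dots,m\}$ with $m\ge1$. Let $\mathcal J$ be an interval that starts at $m+1$, and assume $\lambda:=\lambda_{m+1}>0$. Put*
$$\xi:=X_{\mathcal J},\qquad t:=\langle X_{\mathcal I},v_{\mathcal I}\rangle,\qquad\tau:=\langle\xi,v_{\mathcal J}\rangle,\qquad s:=\xi^tQ_{\mathcal J}\xi.$$
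*For $0\le n\le2j$,*
$$\mathbb E\big|\tilde{\mathbb E}\,t^n\tau\big|+\mathbb E\big|\tilde{\mathbb E}\,t^n(\tau^2-s)\big|=o(1).$$

*Proof.* We replace $X_{\mathcal I}$ with a noisy observation that says little about $\xi$. Pinning will show that the noise is harmless. Note that $\lambda=o(1)$ by (A.3).

**Step 1: Add noise.** Fix $\sigma\ge1$. Let $\Gamma:=\operatorname{diag}(\sqrt{\lambda/\lambda_i})_{i\in\mathcal I}$, and define
$$u:=\Gamma v_{\mathcal I},\qquad Y:=X_{\mathcal I}+\sigma\Gamma G.$$
Then $\|\Gamma\|\le1$, $\tilde{\mathbb E}uu^t=\lambda I$, and $\tilde{\mathbb E}v_{\mathcal J}u^t=0$. Also, $\langle Y,v_{\mathcal I}\rangle=t+\sigma\langle G,u\rangle$.

The mutual information of $\xi$ and $Y$ is at most that of $X_{\mathcal I}$ and $Y$. Comparing the conditional law of $Y$ with the law of $\sigma\Gamma G$ bounds the latter by
$$\frac{\mathbb E\|\Gamma^{-1}X_{\mathcal I}\|^2}{2\sigma^2}=\frac{\sum_{i\in\mathcal I}\lambda_i\mathbb EX_i^2}{2\sigma^2\lambda}\le\frac{K^2}{2\sigma^2\lambda}.$$
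Lemma A.5 now splits $\xi=\xi'+\xi''$ with
$$\mathbb E\|\xi'\|^2\le\frac{4K^4}{\sigma^2\lambda},\qquad\mathbb E[\xi''\xi''^{\,t}\mid Y]\preceq4K^2I.\tag{A.5}$$

**Step 2: Remove the bias.** Let $H_n(y;w):=\mathbb E_g(y+\mathrm i\sqrt w\,g)^n$ be the Hermite polynomial, which is a real polynomial in $y$ and $w$. Set
$$f:=H_n(\langle Y,v_{\mathcal I}\rangle;\ \sigma^2\|u\|^2),\qquad f':=\partial_yH_n(\langle Y,v_{\mathcal I}\rangle;\ \sigma^2\|u\|^2).$$
As polynomials in $v$, these satisfy $\mathbb E_Gf=t^n$ and $\nabla_Gf=\sigma f'u$. Define
$$y_1:=\tilde{\mathbb E}[fv_{\mathcal J}],\qquad\Theta:=\tilde{\mathbb E}\big[f\,(v_{\mathcal J}v_{\mathcal J}^t-Q_{\mathcal J})\big],\qquad y_2:=\Theta\xi.$$
Both $y_1$ and $\Theta$ are functions of $Y$ alone. By Jensen's inequality, it suffices to bound $\mathbb E|\langle\xi,y_1\rangle|$ and $\mathbb E|\xi^t\Theta\xi|$.

The vector $(Y,\xi)$ is $\sqrt{K^2+\sigma^2}$-subgaussian. So the moment bounds apply to $f$, $f'$, and $f'\tau$, with constants that depend on $\sigma$. In particular, Lemma A.4 gives
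$$\mathbb E\|\Theta\|_{S_1}=o(1),\qquad\mathbb E\|\Theta\|_F^2=o(1)\,\lambda.\tag{A.6}$$

**Step 3: Control the variance.** We claim that
$$\mathbb E\|y_1\|^2+\mathbb E\|y_2\|^2\le(C+o(1))\,\lambda,\tag{A.7}$$
where $C$ does *not* depend on $\sigma$. The conditional means are
$$\mathbb E_Gy_1=\tilde{\mathbb E}[t^nv_{\mathcal J}],\qquad\mathbb E_Gy_2=\tilde{\mathbb E}[t^n\tau v_{\mathcal J}]-(\tilde{\mathbb E}t^n)\,Q_{\mathcal J}\xi.$$
By (A.1), the inequality $\|Q_{\mathcal J}\xi\|^2\le\lambda s$, and the moment bounds for $X$, their expected squared norms are at most $C\lambda$.

The Jacobians of $y_1$ and $y_2$ with respect to $G$ are
$$\sigma\,\tilde{\mathbb E}[f'v_{\mathcal J}u^t]\qquad\text{and}\qquad\sigma\,\tilde{\mathbb E}[f'\tau\,v_{\mathcal J}u^t]-\sigma\,Q_{\mathcal J}\xi\,(\tilde{\mathbb E}f'u)^t.$$
Since $\tilde{\mathbb E}v_{\mathcal J}u^t=0$, Lemma A.4 shows that the first two of these three matrices have expected squared Frobenius norm $o(1)\lambda$. By (A.1), the squared Frobenius norm of the third is at most $\sigma^2\lambda^2s\,\tilde{\mathbb E}f'^2$, whose expectation is also $o(1)\lambda$. The Gaussian Poincaré inequality, applied conditionally on $X$, yields (A.7).

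**Step 4: Combine the bounds.** From (A.5) and (A.7),
$$\mathbb E|\langle\xi,y_1\rangle|\le\Big(\frac{2K^2}{\sigma\sqrt\lambda}+2K\Big)\big(\mathbb E\|y_1\|^2\big)^{1/2}\le\frac C\sigma+o(1).$$
For the quadratic term, write
$$\xi^t\Theta\xi=\langle\xi',y_2\rangle+\langle\xi',\Theta\xi''\rangle+\langle\xi'',\Theta\xi''\rangle.$$
As before, the first summand has expected absolute value at most $C/\sigma+o(1)$. Because $\Theta$ is a function of $Y$, relations (A.5) and (A.6) give
$$\mathbb E|\langle\xi',\Theta\xi''\rangle|\le\frac{2K^2}{\sigma\sqrt\lambda}\big(4K^2\,\mathbb E\|\Theta\|_F^2\big)^{1/2}=o(1),$$
$$\mathbb E|\langle\xi'',\Theta\xi''\rangle|\le4K^2\,\mathbb E\|\Theta\|_{S_1}=o(1).$$
Let $\eta\to0$, and then let $\sigma\to\infty$. ∎

### A.3 Proof of Theorem A.1

If $\lambda_i=0$, Cauchy–Schwarz shows that $v_i$ contributes nothing to $\tilde{\mathbb E}\langle X,v\rangle^{2j}$. We ignore such indices.

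Fix $\mu\in(0,1)$. By (A.3), we may assume $\lambda_2\le\mu$. Divide the indices $i\ge2$ into consecutive intervals $\mathcal J_1,\dots,\mathcal J_m$ with $\operatorname{tr}Q_{\mathcal J_\ell}\le2\mu$ and $m\le2/\mu$. Let $\tau_\ell$ and $s_\ell$ be the quantities $\tau$ and $s$ of Lemma A.6 for $\mathcal J_\ell$. Define
$$t_\ell:=X_1v_1+\sum_{i\le\ell}\tau_i,\qquad w_\ell:=\sum_{i>\ell}s_i,\qquad U_\ell:=\tilde{\mathbb E}\,\mathbb E_g(t_\ell+\sqrt{w_\ell}\,g)^{2j}.$$
Then $U_m=\tilde{\mathbb E}\langle X,v\rangle^{2j}$. Only even powers of $v_1$ occur in $U_0$, so (A.4) gives
$$\|U_0-\mathbb E_g(a+bg)^{2j}\|_{L^2}=o(1).$$

Split the Gaussian in $U_{\ell-1}$ into independent parts with variances $s_\ell$ and $w_\ell$, and expand. We find that $U_\ell-U_{\ell-1}$ is a fixed linear combination of the terms
$$w_\ell^{\,i}\ \tilde{\mathbb E}\big[t_{\ell-1}^n\,(\tau_\ell^r-s_\ell^{r/2}\,\mathbb Eg^r)\big],\qquad n+r+2i=2j,\quad r\ge1.$$

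For $r=1,2$, the pseudo-expectation is $o(1)$ in $L^1$ by Lemma A.6. It is bounded in $L^8$, so it is $o(1)$ in $L^4$ by interpolation. The whole term is thus $o(1)$ in $L^2$.

For $r\ge3$, Lemma A.3 and (A.4) bound the $L^4$ norm of $(\tilde{\mathbb E}\tau_\ell^{2r})^{1/2}$ by $C\mu^{3/2}+o(1)$. Minkowski's inequality bounds the $L^4$ norm of $s_\ell^{r/2}$ by $C\mu^{3/2}$. By Cauchy–Schwarz and the moment bounds, the term has $L^2$ norm at most $C\mu^{3/2}+o(1)$.

Summing over $\ell$ gives $\|U_m-U_0\|_{L^2}\le C\sqrt\mu+o(1)$. Choose $\mu$ small, and then choose $\eta$ small. ∎

## B Thin Slabs: Proof of Lemma 2.2

**The Gaussian calculation.** For real $a$ and $b\ge0$,
$$(a^2+b^2)\ \mathbb P\{|a+bg|\le2h\}\le16h^2+7hb.\tag{B.1}$$
This is clear when $b=0$. If $|a|\le4h$, use the fact that the probability is at most $\min\{1,1.6h/b\}$. If $|a|>4h$, the probability is at most $1.6(h/b)e^{-a^2/(8b^2)}$, while $(a^2+b^2)e^{-a^2/(8b^2)}\le4b^2$.

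**The polynomial.** Let $\varphi:\mathbb R\to[0,2]$ be even and continuous, equal to $2$ on $[-h,h]$, and equal to zero outside $[-2h,2h]$. Put $c:=1/(8K)$. Bernstein's weighted approximation theorem [26] states that polynomials approximate every continuous, compactly supported function in the norm $\sup_te^{-c|t|}|f(t)|$. So for each $\zeta\in(0,1/2]$ there is a polynomial $R$, which we may take to be even, with $|R(t)-\varphi(t)|\le\zeta e^{c|t|}$. It satisfies $R\ge1$ on $[-h,h]$, and
$$R(t)^2\le8\cdot\mathbf 1\{|t|\le2h\}+2\zeta^2e^{2c|t|}.$$

Put $Q':=\tilde{\mathbb E}vv^t$. Define $a$ and $b$ from $Q'$ and $X$ as in Theorem A.1, and let $s:=a^2+b^2=X^tQ'X$. We have $\mathbb Eb\le K$. Convexity and (A.2) give $\mathbb Ee^{s/(4K^2)}\le\sqrt2$. Moreover,
$$\mathbb E_ge^{2c|a+bg|}\le2e^{2c|a|+2c^2b^2}\le2e^{1+s/(32K^2)}.$$
Together with (B.1), these bounds yield
$$\mathbb E\big[s\,R(a+bg)^2\big]\le184\,hK+C\zeta^2K^2\le185\,hK\tag{B.2}$$
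once $\zeta$ is small in terms of $h$ and $K$. This choice fixes $R$ independently of $D$, $X$, and $\tilde{\mathbb E}$.

**Passing to the pseudo-expectation.** Since $\tilde{\mathbb E}$ is $2\eta$-pinned at $Q$, it is also $2\eta$-pinned at its mean $Q'$, and $\|Q-Q'\|_{S_1}\le\sqrt{2\eta}$. Minkowski's inequality gives
$$\|X^tQX-s\|_{L^2}\le CK^2\sqrt\eta.$$
Theorem A.1, applied to each monomial of the even polynomial $R^2$, gives
$$\big\|\tilde{\mathbb E}R(\langle X,v\rangle)^2-\mathbb E_gR(a+bg)^2\big\|_{L^2}\to0\quad\text{as }\eta\to0,$$
uniformly in $D$, $X$, and $\tilde{\mathbb E}$. Each of the four random variables in these two displays is bounded in $L^2$. For small enough $\eta$ and large enough $k_0$, the expectation in Lemma 2.2 is therefore within $5hK$ of the left-hand side of (B.2). ∎

## References

1. G. Lerman, M. B. McCoy, J. A. Tropp, T. Zhang. Robust computation of linear models by convex relaxation. *Found. Comput. Math.* 15 (2015).
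2. M. Hardt, A. Moitra. Algorithms and hardness for robust subspace recovery. *COLT* (2013).
3. G. Lerman, T. Maunu. An overview of robust subspace recovery. *Proc. IEEE* 106 (2018).
4. T. Zhang. Robust subspace recovery by Tyler's M-estimator. *Inf. Inference* 5 (2016).
5. G. Lerman, T. Zhang. The sharp phase transition of Tyler's M-estimator for robust subspace recovery. arXiv:2606.06782.
6. T. Maunu, T. Zhang, G. Lerman. A well-tempered landscape for non-convex robust subspace recovery. *J. Mach. Learn. Res.* 20 (2019).
7. A. Bhaskara, A. Chen, A. Perreault, A. Vijayaraghavan. Smoothed analysis in unsupervised learning via decoupling. *FOCS* (2019).
8. C. Gao, L. Shan, V. Srinivas, A. Vijayaraghavan. Learning confidence ellipsoids and applications to robust subspace recovery. arXiv:2512.16875.
9. M. Charikar, J. Steinhardt, G. Valiant. Learning from untrusted data. *STOC* (2017).
10. S. Karmalkar, A. R. Klivans, P. K. Kothari. List-decodable linear regression. *NeurIPS* (2019).
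11. P. Raghavendra, M. Yau. List decodable subspace recovery. *COLT* (2020).
12. A. Bakshi, P. K. Kothari. List-decodable subspace recovery: dimension independent error in polynomial time. *SODA* (2021).
13. M. Ivkov, P. K. Kothari. List-decodable covariance estimation. *STOC* (2022).
14. A. Bakshi, P. K. Kothari, G. Rajendran, M. Tulsiani, A. Vijayaraghavan. Efficient certificates of anti-concentration beyond Gaussians. arXiv:2405.15084.
15. I. Diakonikolas, D. M. Kane, J. C. H. Lee, A. Pensia, T. Pittas. A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. *NeurIPS* (2023).
16. I. Diakonikolas, S. B. Hopkins, A. Pensia, S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. arXiv:2410.21194.
17. A. Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
18. I. Diakonikolas, D. M. Kane. *Algorithmic High-Dimensional Robust Statistics*. Cambridge Univ. Press (2023).
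19. S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. *J. ACM* 63 (2016).
20. R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23 (2013).
21. B. Barak, P. K. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. *STOC* (2017).
22. V. N. Sudakov. Typical distributions of linear functionals in finite-dimensional spaces of high dimension. *Dokl. Akad. Nauk SSSR* 243 (1978).
23. R. Latała. Estimates of moments and tails of Gaussian chaoses. *Ann. Probab.* 34 (2006).
24. J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
25. R. Vershynin. *High-Dimensional Probability*. Cambridge Univ. Press (2018).
26. D. S. Lubinsky. A survey of weighted polynomial approximation with exponential weights. *Surv. Approx. Theory* 3 (2007).
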